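\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{mytheorem}{Theorem}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bV}{\mathbb V}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
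\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Iwasawa Main Conjecture over global function fields]{The Iwasawa Main Conjecture for abelian varieties over $\Z_p^d$-extensions of global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$ and let $L/K$ be a $\Z_p^d$-extension ramified at finitely many places. We prove Tan's Iwasawa Main Conjecture for ordinary elliptic curves over $L$ in full. This removes both the $\mu$-invariant hypothesis and the semistability hypothesis from the theorem of Tan, Trihan and Tsoi. More generally, for an abelian variety $A/K$ we show that the dual Selmer group over $L$ is finitely generated exactly when $A$ is potentially ordinary at the ramified places. Whenever this is so, we construct a $p$-adic $L$-function and prove that it generates the characteristic ideal. The prime $p=2$ is included, and the reduction at the unramified places is arbitrary.
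\end{abstract}
\maketitle

\section{Introduction}\label{s:int}

A main conjecture identifies the characteristic ideal of a Selmer module with the ideal generated by a $p$-adic $L$-function. A global function field $K$ of characteristic $p$ has a large supply of $\Z_p^d$-extensions over which one can ask for such an identity. All of them, apart from the constant $\Z_p$-extension $L_0$, are wildly ramified.

Lai, Longhi, Tan and Trihan proved the main conjecture for semistable abelian varieties over $L_0$ \cite{llttA}, and for constant ordinary abelian varieties \cite{llttB}. Vauclair and Trihan treated semistable abelian varieties over certain unramified $p$-adic Lie extensions \cite{vt}. For ordinary elliptic curves over ramified $\Z_p^d$-extensions the conjecture was formulated by Tan \cite{tan26}. Tan, Trihan and Tsoi \cite[Theorem 3]{ttt} proved it under two further assumptions: the curve is semistable everywhere, and the $\mu$-invariant of its $p$-adic $L$-function over $LL_0$ is unchanged by specialization to $L_0$.

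In this article we remove both assumptions. We then extend the result to abelian varieties of any dimension, under a condition at the ramified places which we show to be necessary.

\subsection{The main conjecture for elliptic curves}
Let $A/K$ be an abelian variety and $L/K$ a $\Z_p^d$-extension whose ramification locus $S$ is finite. Write $\Gamma=\Gal(L/K)$ and $\Lambda_\Gamma=\Z_p[[\Gamma]]$, and let $X_L$ be the Pontryagin dual of $\Sel_{p^\infty}(A/L)$. A finitely generated $\Lambda_\Gamma$-module has a characteristic ideal $\CH_{\Lambda_\Gamma}$, which is zero by convention if the module is not torsion.

Suppose that $A$ is an ordinary elliptic curve with good ordinary or multiplicative reduction at each $v\in S$. Tan \cite{tan26} defines an element $\mathscr L_{A/L}\in\Lambda_\Gamma[1/p]$ interpolating the twisted Hasse--Weil $L$-values; its interpolation formula is recalled in \S\ref{su:ell}. Our first result is his conjecture.

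\begin{mytheorem}\label{t:ell}
Let $A/K$ be an ordinary elliptic curve with good ordinary or multiplicative reduction at each $v\in S$. Then $\mathscr L_{A/L}\in\Lambda_\Gamma$, and
\[
(\mathscr L_{A/L})=\CH_{\Lambda_\Gamma}(X_L).
\]
\end{mytheorem}

The case $d=0$ is proved in \cite{tan26}. From now on we assume $d\geq1$.

\subsection{The condition at the ramified places}
We call $A$ \emph{potentially ordinary} at $v$ if, over some finite separable extension of $K_v$, the identity component of the special fibre of its N\'eron model is an extension of an ordinary abelian variety by a torus. This allows additive reduction.

\begin{mytheorem}\label{t:fg}
For any abelian variety $A/K$, the module $X_L$ is finitely generated over $\Lambda_\Gamma$ if and only if $A$ is potentially ordinary at every $v\in S$.
\end{mytheorem}

Tan showed that finite generation holds for good ordinary or split multiplicative reduction along $S$, and that it fails if $S$ contains a place of good reduction of $p$-rank zero; see \cite[\S1.2]{tan14}. For elliptic curves, non-split multiplicative places are also allowed in \cite{tan26,ttt}.

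\subsection{The main conjecture for abelian varieties}\label{su:ab}
Let $C/\F_q$ be the curve with function field $K$ and constant field $\F_q$, let $\kappa$ be its genus, and let $\mathcal A/C$ be the N\'eron model of $A$. Put
\[
g=\dim A,\qquad \mathsf d(A)=g(\kappa-1)-\deg\Lie\mathcal A.
\]
Suppose that $A$ is potentially ordinary at every $v\in S$. Then $\rho_v:=\coh^1_{\text{\'et}}(A_{\bar K_v},\Z_p)$ has rank $g$, and inertia acts on it through a finite quotient. For a representation $r$ of a local Weil group set
\[
e(r)=\frac{L(r,1)}{\varepsilon(r,1)\,L(r^\vee,0)}.
\]
Let $\hat\Gamma$ be the group of finite order characters of $\Gamma$. The numbers to be interpolated are
\begin{equation}\label{e:L}
\mathsf L(\omega)=q^{\mathsf d(A)}\,L_S(A,\omega,1)\prod_{v\in S}\varepsilon(\rho_v,1)\,e(\rho_v\otimes\omega^{-1}),\qquad\omega\in\hat\Gamma.
\end{equation}
The conventions are fixed in \S\ref{su:not}. There we also define two explicit non-zero elements $\dag_{A/L}$ and $\nabla_{A/L}$ of $\Lambda_\Gamma$, which extend those of \cite{tan26}. Both are units if $L\supsetneq L_0$.

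\begin{mytheorem}\label{t:main}
Let $A/K$ be an abelian variety which is potentially ordinary at every $v\in S$. There is a unique $\mathcal L_{A/L}\in\Lambda_\Gamma$ such that
\begin{equation}\label{e:intp}
\omega(\dag_{A/L})\cdot\omega(\mathcal L_{A/L})=\omega(\nabla_{A/L})\cdot\mathsf L(\omega)\qquad\text{for all }\omega\in\hat\Gamma,
\end{equation}
and this element satisfies
\[
(\mathcal L_{A/L})=\CH_{\Lambda_\Gamma}(X_L).
\]
\end{mytheorem}

By Theorem \ref{t:fg}, this covers every pair $(A,L)$ with $S$ finite for which the right-hand side is defined.

\subsection{The method}
The $\chi$-formula of \cite{ttt} compares the two sides along $L_0$ after twisting by one finite order character at a time. An example in \cite[\S3.2]{ttt} shows that such comparisons do not determine a principal ideal. We compare the two sides instead over the rings $\Z_p[G][[\Gal(L_0/K)]]$ with $G$ finite. These retain the congruences between characters, so that one can pass to the limit.

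At each bad or ramified place we first impose a small local condition, built from an overconvergent basis of the Dieudonn\'e module. The determinant of the resulting Selmer complex is a ratio of Fredholm determinants, and hence an $L$-value. At an unramified place we compare this condition with the Kummer condition by means of the Robba ring. At a ramified place we compare it with the ordinary condition by means of the Katz--Gabber extension, and the functional equation then produces the factor $e(\rho_v\otimes\omega^{-1})$. All this is done up to a constant. The constant is found at the end from the Birch and Swinnerton-Dyer formula for twists of analytic rank zero.

Small local conditions are used in this subject by Kato and Trihan \cite{kt}, and equivariantly by Burns, Kakde and Kim \cite{bkk}. The formalism of Selmer complexes is due to Nekov\'a\v r \cite{nek}.

\subsection{Notations}\label{su:not}
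We write $A^t$ for the dual of $A$, and $Y^\wedge$ for the $p$-adic completion of an abelian group $Y$. For a place $v$, let $\F_v$, $q_v$, $I_v$ and $\Phi_v$ be the residue field, its order, the inertia group and a geometric Frobenius. Let $[v]$ be the arithmetic Frobenius and $\Gamma_v\subset\Gamma$ the decomposition group. The absolute Galois group of a field $E$ is $G_E$. We fix an isomorphism $\bar\Q_p\simeq\mathbb C$.

\subsubsection{$L$-functions and local constants}
We put $L(r,s)=\det(1-q_v^{-s}\Phi_v\mid r^{I_v})^{-1}$. By $\varepsilon(r,s)$ we mean Deligne's local constant \cite{del}, for a fixed additive character and Haar measure. A different choice multiplies \eqref{e:L} by $\omega(\gamma)$ for a fixed $\gamma\in\Gamma$. For $\ell\neq p$ let
\[
L_S(A,\omega,s)=\prod_{v\notin S}\det\bigl(1-\omega([v])q_v^{-s}\Phi_v\mid\coh^1(A_{\bar K},\Q_\ell)^{I_v}\bigr)^{-1}.
\]
This rational function of $q^{-s}$ has no pole at $s=1$, for reasons of weight. The Frobenius eigenvalues of $\rho_v$ are $p$-adic units, so $\mathsf L(\omega)$ is always finite.

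\subsubsection{The elements $\dag_{A/L}$ and $\nabla_{A/L}$}
Let $m_v$ be the Tamagawa number of $A^t$ at $v$. Put $\dag_{A/L}=\prod_v\dag_v$, where:
\begin{enumerate}
\item[(a)] $\dag_v=m_v$ if $\Gamma_v=0$;
\item[(b)] if $v\in S$ and $\Gamma_v\simeq\Z_p$ has generator $\sigma_v$, then $\dag_v$ is the characteristic polynomial of $\sigma_v$ on $(\Q_p\otimes\rho_v)^{G_{LK_v}}$, evaluated at $\sigma_v\in\Lambda_\Gamma$;
\item[(c)] $\dag_v=1$ otherwise.
\end{enumerate}
Let $\nabla_{A/L}$ be a generator of $\CH_{\Lambda_\Gamma}(T_p(A^t(L)))\cdot\CH_{\Lambda_\Gamma}(A(L)[p^\infty]^\vee)$. If $d\geq2$ we take $\nabla_{A/L}=1$.

\subsubsection{The rings $\Lambda_n$}
Put $\tilde L=LL_0$, $\tilde\Gamma=\Gal(\tilde L/K)$, $\Gamma_0=\Gal(L_0/K)$ and $H=\Gal(\tilde L/L_0)$. Fix a splitting $\tilde\Gamma=H\times\Gamma_0$ and let
\[
\Lambda_n=\Z_p[H/H^{p^n}][[\Gamma_0]],\qquad\tilde\Lambda=\Lambda_{\tilde\Gamma}=\varprojlim\Lambda_n.
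\]
Write $Q(R)$ for the total ring of fractions of $R$. On the characters of $\tilde\Gamma$ with a given restriction to $H$, the number $\mathsf L(\omega)$ is a non-zero rational function of the value of $\omega$ at the Frobenius of $\Gamma_0$. Hence \eqref{e:L} defines compatible elements $\mathsf L_n\in(\bar\Q_p\otimes_{\Q_p}Q(\Lambda_n))^\times$. In the same way the numbers $e(\rho_v\otimes\omega^{-1})$ define elements $\mathsf e_{v,n}$. For units $x,y$ of $\bar\Q_p\otimes_{\Q_p}Q(R)$ we write
\[
x\doteq y\quad\text{if}\quad x/y\in\bar\Q_p^\times\cdot(\bar\Z_p\otimes_{\Z_p}R)^\times.
\]

\subsubsection{Characteristic elements}\label{ss:ch}
A \emph{coefficient ring} is a $p$-torsion-free complete noetherian local ring $(R,\fm)$ with residue field $\F_p$. We use two forms of Nakayama's lemma for flat, $\fm$-adically complete modules. A map between them that is injective modulo $\fm$ is split injective. A bounded complex of them is perfect if its reduction modulo $\fm$ has finite cohomology.

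A perfect complex $Y$ is \emph{torsion} if $Y\otimes Q(R)$ is acyclic. Its determinant then defines $\ch(Y)\in Q(R)^\times/R^\times$, normalized so that $[R\xrightarrow{a}R]$ in degrees $1,2$ has class $a$. This class is multiplicative in exact triangles. If $R$ is regular, it generates $\prod_i\CH_R(\coh^iY)^{(-1)^i}$. Suppose that $R$ is a domain, that $R\to R'$ is a surjection of coefficient rings and that $Y\otimes^{\mathbb L}R'$ is torsion. Then $Y$ becomes acyclic on inverting the elements whose images in $R'$ are non-zero-divisors. So $\ch(Y)$ is a unit of this localization, and it maps to $\ch(Y\otimes^{\mathbb L}R')$.

\subsection*{Organization of the article}
In \S\ref{s:det} we construct the small local conditions and prove the determinant formula. In \S\ref{s:loc} we compare them with the Kummer and ordinary conditions. Theorems \ref{t:main} and \ref{t:ell} are proved in \S\ref{s:imc}, and the proof of Theorem \ref{t:fg} is completed in \S\ref{s:non}. Until \S\ref{s:non} we assume that $A$ is potentially ordinary at every $v\in S$.

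\section{The determinant formula}\label{s:det}

\subsection{Flat and syntomic cohomology}
Let $\bar B$ be a Dedekind domain or a field of characteristic $p$ with a $p$-basis $\{s\}$. Let $B$ be its $p$-complete flat lift, with a lift of $s$ and a lift $\sigma$ of Frobenius. For a $p$-divisible group $\cG/\bar B$, let $M=M(\cG)$ be the value on $B$ of the contravariant Dieudonn\'e crystal of the Cartier dual of $\cG$. It carries a connection $\nabla$ and a Frobenius $F$. The map $\varphi=F/p$ sends $\Fil M:=\ker(M\to\Lie\cG)$ into $M$. Define a complex in degrees $0,1,2$ by
\[
\Syn(M)=[\,\Fil M\longrightarrow M\oplus M\,ds\longrightarrow M\,ds\,],
\]
with differentials $x\mapsto((1-\varphi)x,\nabla x)$ and $(y,z)\mapsto\nabla y-(1-\varphi)z$.

The next lemma goes back to \cite{bau,kt}, and is proved for odd $p$ in \cite[Theorem 1.1]{tv}. We recall why it holds for all $p$; compare also \cite{mon}.

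\begin{lemma}\label{l:comp}
There are isomorphisms $\coh^i_{\rm fl}(\bar B,\cG[p^m])\simeq\coh^i(\Syn(M)/p^m)$, functorial in $\cG$, $m$ and $(B,\sigma)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a quasiregular semiperfect $\bar B$-algebra. Let $\mathbb M(\Sigma)$ be the value of the crystal on the $p$-torsion-free ring $A_{\rm crys}(\Sigma)$. For every $p$, the Dieudonn\'e functor is an equivalence between $p$-divisible groups over $\Sigma$ and windows over $A_{\rm crys}(\Sigma)$ (\cite[\S4]{alb}, extending \cite{lau}). The kernel of $1-\varphi:\Fil\mathbb M(\Sigma)\to\mathbb M(\Sigma)$ is therefore $\Hom_\Sigma(\Q_p/\Z_p,\cG)$. An element of $\mathbb M(\Sigma)$ defines an extension of windows, hence an extension of $\Q_p/\Z_p$ by $\cG$. It lies in the image of $1-\varphi$ over any cover splitting this extension, for instance over the associated $T_p\cG$-torsor. Thus
\[
0\to T_p\cG\to\Fil\mathbb M\xrightarrow{1-\varphi}\mathbb M\to0
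\]
is exact on the quasisyntomic site. This site computes the flat cohomology of $\cG[p^m]$, as one sees from a resolution by smooth group schemes.

The cohomology of $\mathbb M$ and $\Fil\mathbb M$ is computed on the \v Cech nerve $\Sigma^\bullet$ of $\bar B\to\bar B_{\rm perf}$; see \cite[\S\S4, 8]{bms}. Let $D^n$ be the completed divided power envelope of $A_{\rm crys}(\Sigma^n)[s]\to\Sigma^n$. It is a $p$-torsion-free $B$-algebra with a compatible Frobenius. The maps
\[
\mathbb M(\Sigma^\bullet)\longrightarrow[\mathbb M(D^\bullet)\to\mathbb M(D^\bullet)\,ds]\longleftarrow[M\to M\,ds]
\]
are quasi-isomorphisms, by the Poincar\'e lemma and by descent for crystalline cohomology. They commute with $F$ and with the projections to $\Lie\cG\otimes\Sigma^\bullet$, which resolves $\Lie\cG$. So they induce quasi-isomorphisms on the filtered parts. They commute with $\varphi$ because all terms are $p$-torsion-free.
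\end{proof}

We write $\coh^i(\bar B,T_p\cG)$ for $\coh^i(\Syn(M))$. A $1$-cocycle $(y,z)$ defines an extension $M\oplus Be$ of $M(\Q_p/\Z_p)$ by $M$, with $(1-\varphi)e=y$ and $\nabla e=z$. By construction, and up to a universal sign, this is the Dieudonn\'e module of the corresponding extension of $\Q_p/\Z_p$ by $\cG$. This description of $\coh^1$ does not depend on $\sigma$.

\subsection{Coefficients}
Choose $t\in K$ such that $t:C\to\mathbb P^1_{\F_p}$ is \'etale over $\mathbb G_m$ and $Z:=t^{-1}\{0,\infty\}$ contains $S$ and the bad places of $A$. One may take $t=y^{p^k}-y$ for a separating element $y$ and a sufficiently divisible $k$. Put $U=C\setminus Z$. For a coefficient ring $R$ let
\[
B_R=\varprojlim_i(R/\fm^i)[t^{\pm1}],\qquad\cE_R=\varprojlim_i(R/\fm^i)((t)),
\]
with the $R$-linear Frobenius $\sigma(t)=t^p$. In local statements at $\infty$ we always exchange $t$ and $t^{-1}$.

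A lisse sheaf $\cT$ of finite free $R$-modules on $U$ has an associated unit-root crystal $M(\cT)$, defined modulo each $\fm^i$ by Galois descent. For a $p$-divisible group $\cG/U$ put $M(\cG,\cT)=M(\cG)\otimes M(\cT)$. If $R$ is finite over $\Z_p$, this is $M(\cG\otimes\cT)$. We use the same notation over $\mathbb G_m$ and over local fields.

By restriction of scalars along $t$, we regard $M=M(\cG,\cT)$ as a finite projective module over $B_R$, or over $\cE_R$ in the local case. The word \emph{module} in the rest of this section means an object of this kind. The quotient $M/\Fil M$ is projective over the ring modulo $p$. Trivializing the differentials by $dt/t$ turns $\nabla$ into a derivation $\partial$ with $\partial F=pF\partial$. The differentials of $\Syn(M)$ become
\[
x\mapsto((1-\varphi)x,\partial x),\qquad(y,z)\mapsto\partial y-(1-F)z.
\]

For a coefficient ring $R$ that is a quotient of $\tilde\Lambda$, let $\cT_R$ be $R$ with $G_K$ acting through the inverse of the tautological character. Put $M_R=M(A^t[p^\infty],\cT_R)$, and let $M_{R,v}$ be its localization at $v\in Z$. Let $E/K$ be a finite layer of $\tilde L$ and let $U_E$ be the corresponding cover of $U$. For $R=\Z_p[\Gal(E/K)]$, the complexes $\Syn(M_R)$ and $\Syn(M_{R,v})$ compute the cohomology of $T_pA^t$ over $U_E$ and over $E\otimes K_v$, with the natural Galois action. Projection of group rings induces corestriction.

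\subsection{Small local conditions}\label{su:small}
For a series with coefficients in $R[1/p]$ and $r>0$, put
\[
\nu_r\Bigl(\sum a_jt^j\Bigr)=\inf_j\,(v_p(a_j)+rj),\qquad v_p(a)=\sup\{k: a\in p^kR\}.
\]
The Robba ring $\cR_R$ consists of the series with $\nu_r>-\infty$ for all small $r>0$. Those with coefficients in $R$ form a subring $\cE_R^\dagger$ of $\cE_R$.

A basis $(e_i)$ of a module $M$ over $\cE_R$ is \emph{good} if $\Fil M=\bigoplus\cE_Rd_ie_i$ with $d_i\in\{1,p\}$, and if the matrices of $F$ and $\partial$ have entries in $\cE_R^\dagger$. Fix such a basis. Let $M^\dagger$ and $M_\cR$ be its spans over $\cE^\dagger_R$ and $\cR_R$. A superscript $\geq n$ denotes the elements involving only the $t^je_i$ with $j\geq n$, and $\pr_{\geq n}$, $\pr_{<n}$ are the truncations. Choose $\delta>0$ and an integer $c\geq0$ such that the entries of both matrices have $\nu_\delta\geq-\delta c$. Then
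\begin{equation}\label{e:est}
\nu_\delta(Fx)\geq\nu_{p\delta}(x)-\delta c\geq\nu_\delta(x)+\delta(n-c)\qquad\text{if }\pr_{<n}x=0,\ n\geq0.
\end{equation}
We call an integer $N$ \emph{large} if $\delta(N-2c)\geq2$. Fix a large $N$ and put $\varphi_N=\pr_{\geq N}\circ\varphi$.

\begin{lemma}\label{l:small}
The map $1-\varphi_N$ is bijective on $M_\cR^{\geq N}$. If $y\in M^{\geq N}$ and $x=(1-\varphi_N)^{-1}y$, then $(1-\varphi)x$ and $\partial x$ lie in $M^\dagger$.
\end{lemma}

\begin{proof}
By \eqref{e:est}, $\varphi_N$ raises $\nu_\delta$ by at least $1$. So $x=y+\varphi_Nx$ has a unique solution with $\nu_\delta(x)>-\infty$. For $r\leq\delta$ the equation shows that $\nu_{pr}(x)>-\infty$ implies $\nu_r(x)>-\infty$. Hence $x\in M_\cR^{\geq N}$.

Let $y\in M^{\geq N}$. Then $\nu_\delta(\varphi x)\geq\nu_\delta(x)\geq\delta N$, so $\pr_{<N}\varphi x$ has integral coefficients. Therefore $y':=(1-\varphi)x=y-\pr_{<N}\varphi x$ lies in $M^\dagger$.

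Put $z=\partial x$ and $N'=N-c$. Since $\nu_\delta(z)\geq\delta N'$, the part $z^-=\pr_{<N'}z$ is integral. From $(1-F)z=\partial y'$ we see that $z^+=z-z^-$ satisfies
\[
(1-\pr_{\geq N'}F)z^+=\pr_{\geq N'}(\partial y'+Fz^-).
\]
The right-hand side is integral. The operator $\pr_{\geq N'}F$ preserves integrality and raises $\nu_\delta$ by at least $2$. The geometric series now shows that $z^+$ is integral.
\end{proof}

Define a complex in degrees $0,1$ and its cohomology by
\[
\bV(M)=[\,\Fil M^{\geq N}\xrightarrow{1-\varphi_N}M^{\geq N}\,],\qquad V(M)=\coh^1(\bV(M)).
\]
By the lemma $\coh^0(\bV(M))=0$, and there is a map of complexes $\bV(M)\to\Syn(M)$. It is the inclusion in degree $0$ and $y\mapsto((1-\varphi)x,\partial x)$ in degree $1$. The construction commutes with change of coefficient ring.

\subsection{The determinant of the Selmer complex}
Let $M$ be a module over $B_R$. Suppose that the sum $M_{\rm loc}$ of its localizations at $0$ and $\infty$ is decomposed as $\bigoplus_vM_v$. The \emph{Selmer complex} for local conditions $\mathbb W_v\to\Syn(M_v)$ is
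\[
\Cone\Bigl(\Syn(M)\oplus\bigoplus_v\mathbb W_v\longrightarrow\bigoplus_v\Syn(M_v)\Bigr)[-1].
\]
Assume that each $M_v$ is given a good basis and a large $N_v$. Let $\mathbb C(M)$ be the Selmer complex for the conditions $\bV(M_v)$. Put
\[
M_c=M_{\rm loc}/M,\qquad\Fil M_c=\Fil M_{\rm loc}/\Fil M,\qquad M^\geq=\bigoplus_vM_v^{\geq N_v}.
\]
We assume that
\begin{equation}\label{e:inj}
M^\geq\to M_c\ \text{ and }\ M^\geq/\Fil M^\geq\to M_c/\Fil M_c\ \text{ are injective modulo }\fm.
\end{equation}
The kernels modulo $\fm$ are spaces of sections of vector bundles on $\mathbb P^1$. So \eqref{e:inj} holds once the $N_v$ are big enough. For $M=M_R$ it suffices to enlarge a single $N_v$, because $U$ is connected and a non-zero section has a non-zero germ at each $v\in Z$. Finally, put
\[
L(M,T)=\exp\sum_{k\geq1}\frac{T^k}{k}\sum_{\zeta^{p^k-1}=1}\tr(F^k\mid M_{t=\zeta}).
\]

\begin{proposition}\label{p:det}
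There is a $p$-adically entire series $\Delta(T)\in1+TR[[T]]$ with the following properties.
\begin{enumerate}
\item $L(M,T)=\Delta(T)/\Delta(pT)$.
\item The complex $[M_c\xrightarrow{1-F}M_c]$ is quasi-isomorphic to a square matrix over $R$ with determinant in $R^\times\Delta(1)$.
\item $\mathbb C(M)$ is perfect. If $\Delta(1/p)$ and $\Delta(1)$ are non-zero-divisors, it is torsion and $\ch\mathbb C(M)\doteq\Delta(1/p)/\Delta(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The cokernels in \eqref{e:inj} are finite modulo $\fm$. So $M_c/M^\geq$ is finite free, and its quotient by $\Fil M_c/\Fil M^\geq$ is isomorphic to $(R/p)^a$ for some $a$. We can therefore write
\[
M_c=\mathsf P\oplus M^\geq,\qquad\Fil M_c=\mathsf P'\oplus\Fil M^\geq,
\]
where $\mathsf P'\subset\mathsf P$ is an inclusion of finite free modules with determinant $p^a$.

Give $M_c[1/p]$ the valuation $\nu$ which is the minimum of $v_p$ on $\mathsf P$ and of the $\nu_{\delta_v}-\delta_vN_v$ on the $M_v^{\geq N_v}$. Let $\mathcal B=\mathsf P[1/p]\oplus\mathcal B^\geq$ be the completion. A basis of $\mathsf P$ together with the $t^ne_i$ is an orthogonal basis of $\mathcal B$. Since $\nu\geq0$ on $M_c$, the image in $\mathcal B$ of any $z\in M_v[1/p]$ has $\nu\geq\nu_{\delta_v}(z)-\delta_vN_v$. By \eqref{e:est}, each of $\varphi$, $\varphi_N$ and $\pr_{<N}\varphi$ raises the valuation of $t^ne_i$ by at least $\delta_v(n-c_v)-1\geq1$. These operators are thus compact, and we may use Fredholm determinants \cite{ser}, \cite[Part A]{col}. Put $\Delta(T)=\det(1-TF\mid\mathcal B)$.

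Define $\lambda:\mathcal B\to\mathcal B$ to be zero on $\mathsf P$ and $\pr_{<N}\varphi\circ(1-\varphi_N)^{-1}$ on $\mathcal B^\geq$. It is compact, raises $\nu$ by at least $1$, and maps $M_c$ into $pM_c$. So $1-\lambda$ is an automorphism of both $M_c$ and $\mathcal B$. The operator $\Theta=(1-\lambda)^{-1}(1-\varphi)$ maps $\Fil M_c$ into $M_c$ and equals $1-\varphi_N$ on $\mathcal B^\geq$. It follows that
\[
\Cone\Bigl(\bigoplus_v\bV(M_v)\to[\Fil M_c\xrightarrow{1-\varphi}M_c]\Bigr)\simeq[\mathsf P'\to\mathsf P],
\]
where the last map is induced by $\Theta$. Its determinant is
\[
p^a\det(\Theta\mid\mathcal B/\mathcal B^\geq)=\frac{p^a\,\Delta(1/p)}{\det(1-\lambda)\det(1-\varphi_N\mid\mathcal B^\geq)}.
\]
Both factors in the denominator lie in $1+pR$.

Now repeat the argument with $M$ and $F$ in place of $\Fil M$ and $\varphi$. As $1-\pr_{\geq N}F$ is bijective on $M^\geq$, we obtain (2). The complex $\mathbb C(M)[1]$ is quasi-isomorphic to $\Cone(\bigoplus\bV(M_v)\to\Syn(M_c))$. This is an extension of the cone above by $[M_c\xrightarrow{1-F}M_c]$ placed in degrees $1,2$, which gives (3).

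Assertion (1) is Dwork's trace formula
\[
(p^k-1)\tr(F^k\mid\mathcal B)=\sum_{\zeta^{p^k-1}=1}\tr(F^k\mid M_{t=\zeta}).
\]
We check it modulo $\fm^i$, in the manner of \cite{and}. The local matrices of $F$ then have poles of finite order. So $F(t^n\mathcal N)\subset t^{pn-O(1)}\mathcal N$ for any free lattice $\mathcal N\subset M_{\rm loc}$. For $n\gg0$ the trace of $F^k$ on the finite free module $M_c/t^n\mathcal N$ is independent of $n$ and $\mathcal N$, since two such modules are quotients of a third by direct summands killed by $F$. For $\mathcal N=M^\geq$ this trace is $\tr(F^k\mid\mathcal B)$. After adding a projective module on which $F=0$, we may assume that $M$ is free and that $\mathcal N$ is spanned by a global basis. Then $M_c$ consists of vectors of doubly infinite series. Let $\sum b_jt^j$ be the trace of the matrix of $F^k$. The trace of the operator $F^k$ is then $\sum_jb_{(1-p^k)j}$, and the formula follows.
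\end{proof}

\begin{remark}\label{r:nzd}
In our applications $R=\Lambda_n$. As $\omega$ runs through the characters with a given restriction to $H$, the specializations of $\Delta(T)$ are then the series $\Delta_0(bT)$, $b\in\mu_{p^\infty}$, for one entire series $\Delta_0\neq0$. Such a series has finitely many zeros on each circle. Hence $\Delta(1/p)$ and $\Delta(1)$ are non-zero-divisors.
\end{remark}

\section{The local factors}\label{s:loc}

Fix $v\in Z$ and a finite Galois extension $K'/K_v$ over which $A$ is semistable. Let $G'$ be its group and $\cO'$ its ring of integers. The formal group $\cF'$ of the N\'eron model of $A^t_{K'}$ is a connected $p$-divisible group over $\cO'$. Its generic fibre descends to a subgroup $\cF_v\subset A^t[p^\infty]_{K_v}$ with \'etale quotient. Put $M^\cF_{R,v}=M(\cF_v,\cT_R)$. If $v\in S$, then $\cF_v=\rho_v\otimes\mu_{p^\infty}$.

For a finite separable extension $E/K_v$, let $\cF(E)$ be the group of points of $A^t(E)$ which lie in the formal group over $EK'$. We have $\coh^0(E,T_pA^t)=0$, since $A^t(E)$ is profinite. So restriction identifies $\coh^1(E,T_pA^t)$ and $\coh^1(E,T_p\cF_v)$ with the Galois invariants of the same groups over $EK'$. By Kummer theory, $\cF(E)$ is thus a subgroup of both $A^t(E)^\wedge$ and $\coh^1(E,T_p\cF_v)$, compatibly with their maps to $\coh^1(E,T_pA^t)$.

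Let $K_{v,n}$ be the layers of the unramified $\Z_p$-extension of $K_v$, and let $\Omega_v$ be its Iwasawa algebra. For $v\notin S$ there is a natural map $\Omega_v\to\tilde\Lambda$, and $M_{R,v}$ comes by base change from the analogous module $M_{\Omega_v,v}$.

\subsection{Good bases}
Let $\cE_v^\dagger$ be the unramified extension of the henselian discrete valuation ring $\cE^\dagger_{\Z_p}$ with residue field $K_v$. It is the ring of overconvergent series over $W(\F_v)$ in a lift of a uniformizer \cite{mat}. We use three known facts.
\begin{itemize}
\item The Dieudonn\'e isocrystal of $A^t/U$ is overconvergent \cite[\S4]{kt}, \cite{ete}.
\item Completion of $(\varphi,\nabla)$-modules over $\cE_v^\dagger[1/p]$ is fully faithful \cite[Theorem 5.1]{ked}.
\item The categories of $(\varphi,\nabla)$-modules over this field, over its completion and over the Robba ring are compatibly independent of the lift of Frobenius \cite[\S3.4]{tsu}.
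\end{itemize}

\begin{lemma}\label{l:basis}
Let $R=\Omega_v$ if $v\notin S$, and $R=\Lambda_n$ if $v\in S$. Then $M_{R,v}$ has a good basis containing a good basis of $M^\cF_{R,v}$. For large $N$, the map $\bV(M^\cF_{R,v})\to\bV(M_{R,v})$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Intersecting $M(A^t[p^\infty]_{K_v})$ with its overconvergent isocrystal gives a lattice $M^\dagger$ over $\cE_v^\dagger$, stable under $F$ and $\partial$. The intersection $M^\dagger\cap M(\cF_v)$ spans $M(\cF_v)$. Indeed, over $K'$ this follows from full faithfulness, because $\cF'$ supplies an overconvergent model of $M(\cF_v)$, and it then descends to $K_v$. Choose a basis of the intersection over $\cE^\dagger_{\Z_p}$ adapted to $\Fil$. Since $\Fil$ is everything on the \'etale quotient, we can extend it to a basis $(e_i)$ of $M^\dagger$ by elements of $\Fil$.

Next, $M(\cT_R)$ has a local generator $\theta$ with $F\theta=\beta\theta$ and $\partial\theta=\beta'\theta$, where $\beta^{\pm1},\beta'\in\cE_v^\dagger\otimes_{\Z_p}R$. For an unramified character, take a generator defined over $W(\F_v)\otimes R$. For the character with values in $\Z_p[H/H^{p^n}]$, take a normal basis generator of the corresponding Galois algebra over $\cE^\dagger_v$. For $\Lambda_n$, take the product of the two. Then $(e_i\otimes\theta)$ is the required basis. On $M_{R,v}/M^\cF_{R,v}$ the operator $\varphi_N$ is integral and contracting, so the complex $\bV$ of this quotient is acyclic.
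\end{proof}

For $v\notin S$ we fix such a basis and a large $N_v$ over $\Omega_v$, and we use them for every coefficient ring by base change. If $S=\emptyset$, we take the $N_v$ big enough for \eqref{e:inj} to hold.

\subsection{The unramified places}
Let $v\in Z\setminus S$. For a coefficient ring $R$ which is a quotient of $\Omega_v$, put $V_R=V(M^\cF_{R,v})=V(M_{R,v})$ and $\mathsf H_R=\coh^1(\cO',T_p\cF'\otimes\cT_R)$. The following lemma is an analogue of the Bloch--Kato exponential map.

\begin{lemma}\label{l:exp}
Suppose that $R$ is finite over $\Z_p$. The map $V_R\to\coh^1(K',T_p\cF'\otimes\cT_R)$ embeds $V_R$ in $\mathsf H_R^{G'}$, and the cokernel of this embedding is $\Z_p$-torsion.
\end{lemma}

\begin{proof}
Put $D=(M^\cF_{R,v})^\dagger[1/p]$, and let $D_\cR$ be its extension to the Robba ring. Let $\mathrm E(D)$ be the subspace of $D_\cR/D$ killed by $1-\varphi$ and $\nabla$. Every class in $D_\cR/D$ has a representative $x$ with $\pr_{<N}x=0$, unique up to elements with bounded coefficients. So by Lemma \ref{l:small} the map $y\mapsto(1-\varphi_N)^{-1}y$ gives $V_R[1/p]\simeq\mathrm E(D)$.

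The space $\mathrm E(D)$ classifies extensions of the unit object by $D$ together with a splitting over the Robba ring. Its map to $\coh^1(K_v,T_p\cF_v\otimes\cT_R)[1/p]$ forgets the splitting and completes. Hence the space and the map are independent of the lift of Frobenius. By Galois descent $\mathrm E(D)=\mathrm E(D')^{G'}$, where $D'$ is the base change to $K'$.

Write $\cO'=k'[[s]]$ and use the lift $s\mapsto s^p$. Then $D'$ comes from the module $M^+=M(\cF'\otimes\cT_R)$ over $W(k')[[s]]$. Let $M^+_{\rm an}$ be its extension to the ring of analytic functions on the open unit disc, so that $D'_\cR/D'=M^+_{\rm an}/M^+[1/p]$. The geometric series shows that $1-\varphi$ is bijective on $sM^+_{\rm an}$ and on $M^+_{\rm an}\,ds$. It is also bijective on $M^+_{\rm an}/s$, where the slopes of $F$ are less than $1$ because $\cF'$ is connected. So the syntomic complex of $M^+_{\rm an}$ is acyclic, and the connecting map gives $\mathrm E(D')\simeq\mathsf H_R[1/p]$. Thus $V_R[1/p]\simeq\mathsf H_R^{G'}[1/p]$, compatibly with the maps to cohomology over $K'$.

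For a finite flat group scheme over $\cO'$, restriction to $K'$ is bijective on $\coh^0$ and injective on $\coh^1$. Hence $\mathsf H_R$ embeds in $\coh^1(K',T_p\cF'\otimes\cT_R)$ with torsion-free cokernel, and so it contains the image of $V_R$. Finally, $V_R[p]=\coh^0(\bV/p)$ embeds in $\coh^0(\Syn/p)$ over $K'$. The latter group is the $p$-torsion of $\coh^1(\Syn)$, because $\coh^0(\Syn)=0$. This proves injectivity.
\end{proof}

For $R=\Z_p[\Gal(K_{v,n}/K_v)]$ we have $\mathsf H_R^{G'}=\cF(K_{v,n})$. So the small condition is contained in the Kummer condition. In the limit we obtain $\Omega_v$-modules
\[
V_{\Omega_v}\ \subset\ \mathbf F_v:=\varprojlim\cF(K_{v,n})\ \subset\ \mathbf A_v:=\varprojlim A^t(K_{v,n})^\wedge.
\]
Put $\mathbf Q_v=\mathbf A_v/V_{\Omega_v}$ and
\[
P_v=\det\bigl(1-q_v^{-1}[v]\,\Phi_v\mid\coh^1(A_{\bar K},\Q_\ell)^{I_v}\bigr)\in\Omega_v[1/p].
\]
The hypothesis of the next lemma is always satisfied, as we check in \S\ref{su:cmp}.

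\begin{lemma}\label{l:unr}
Suppose that $A^t(K_v)^\wedge/V_{\Z_p}$ is finitely generated over $\Z_p$. Then $\mathbf Q_v$ is a finitely generated torsion $\Omega_v$-module, and a generator $h_v$ of its characteristic ideal satisfies $h_v\doteq P_v$. The augmentation $h_v(1)$ is non-zero, and $m_vh_v(1)$ is the order of $A^t(K_v)^\wedge/V_{\Z_p}$ up to a $p$-adic unit.
\end{lemma}

\begin{proof}
Let $\mathcal A^\circ$ be the identity component of the N\'eron model of $A^t$ over $\cO_v$. The component groups vanish in the limit defining $\mathbf A_v$. By Lang's theorem the points of $\mathcal A^\circ$ in unramified extensions are cohomologically trivial. So the coinvariants of $\mathbf A_v$ are $\mathcal A^\circ(\cO_v)^\wedge$, while its invariants are zero. Since $V_{\Z_p}$ injects into $A^t(K_v)^\wedge$, it follows that $\mathbf Q_v$ has no invariants and has coinvariants $\mathcal A^\circ(\cO_v)^\wedge/V_{\Z_p}$. By compactness $\mathbf Q_v$ is finitely generated. As $P_v(1)\neq0$, it remains to prove that $\mathbf Q_v$ is torsion with $h_v\doteq P_v$.

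Let $f$ be an irreducible distinguished polynomial and $R=\Omega_v/f$. The syntomic complexes over $\cO'$ have compact terms, so $\mathbf F_v=\mathsf H_{\Omega_v}^{G'}$. The long exact sequence for multiplication by $f$ embeds $\mathsf H_{\Omega_v}/f$ in $\mathsf H_R$. Hence in
\[
V_R[1/p]\longrightarrow(\mathbf F_v/f)[1/p]\longrightarrow\mathsf H_R^{G'}[1/p]
\]
the second map is injective. The composite is onto by Lemma \ref{l:exp}, so the first map is onto. Thus $(\mathbf F_v/V_{\Omega_v})/f$ is finite for every $f$, and $\mathbf F_v/V_{\Omega_v}$ is killed by a power of $p$.

The base change map from the special fibre of $\mathcal A^\circ$ to that of the N\'eron model over $\cO'$ is injective on prime-to-$p$ torsion. So its kernel is killed by a power of $p$. Up to modules killed by a power of $p$, the quotient $\mathbf A_v/\mathbf F_v$ is therefore the \'etale $p$-adic Tate module of the abelian part of $\mathcal A^\circ_{\F_v}$. Hence $h_v\doteq\prod_\alpha([v]-\alpha)$, where $\alpha$ runs through the unit Frobenius eigenvalues of that abelian variety. On the other hand, a factor $1-\beta[v]/q_v$ of $P_v$ is $\doteq1$ unless $q_v/\beta$ is a unit, and the units $q_v/\beta$ that occur are exactly the $\alpha$.
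\end{proof}

\subsection{The ramified places}
Let $v\in S$. For a finite separable extension $E/K_v$ put
\[
Y_1(E)=A^t(E)^\wedge/\cF(E),\quad Y_2(E)=\coh^1(E,T_p\cF_v)/\cF(E),\quad Y_3(E)=\coh^2(E,T_p\cF_v).
\]

\begin{lemma}\label{l:Y}
Each $Y_i(E)$ is generated over $\Z_p$ by at most $g$ elements; for $Y_1$ this holds for any type of reduction. If $E$ runs through the layers of a ramified $\Z_p$-extension $E_\infty/K_v$, then $\Q_p\otimes\varprojlim Y_i(E)\simeq(\Q_p\otimes\rho_v)^{G_{E_\infty}}$ as Galois modules, for $i=1,2,3$.
\end{lemma}

\begin{proof}
Local duality gives $Y_3(E)=(\rho_v)_{G_E}$. For $i=1,2$ we have $Y_i(E)\subset Y_i(EK')$. If $E\supset K'$, then $Y_1(E)$ is the $p$-part of the group of rational points of the special fibre of the N\'eron model, and the normalized valuation identifies $Y_2(E)$ with $\rho_v^{G_E}$. This proves the first claim.

For the second we may compute over $E'_\infty=E_\infty K'$ and then take invariants under the finite group $\Gal(E'_\infty/E_\infty)$. The field $E'_\infty$ has a finite residue field, so its high layers are totally ramified. Let $X_*$ be the cocharacter lattice of the torus in the semistable reduction of $A^t$. The Frobenius eigenvalues on $\rho_v/(X_*\otimes\Z_p)$ are Weil numbers of non-zero weight. So the invariants and the coinvariants of $\Q_p\otimes\rho_v$ under $G_{E'_\infty}$ both equal $W=(X_*\otimes\Q_p)^{G_{E'_\infty}}$. This settles $i=3$. It also settles $i=2$, since totally ramified norms preserve normalized valuations.

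By Raynaud's uniformization, the geometric component group over $E\supset K'$ is $X_*/e(E/K')X'$ for a fixed sublattice $X'$ of finite index. Totally ramified norms induce the natural projections between these groups. On the identity component of the special fibre they induce multiplication by the degree. So the limit for $i=1$ is a lattice in $W$.
\end{proof}

\subsection{The $\varepsilon$-formula}

\begin{proposition}\label{p:eps}
Let $v\in S$ and $R=\Lambda_n$. For any large $N_v$, the complex
\[
\mathbb E_v=\Cone\bigl(\bV(M^\cF_{R,v})\to\Syn(M^\cF_{R,v})\bigr)
\]
is perfect and torsion, and $\ch\mathbb E_v\doteq\mathsf e_{v,n}$.
\end{proposition}

\begin{proof}
We may assume that $v$ lies over $0$. Let $r_0$ be the induction of $\rho_v\otimes\cT_R$ to $\F_p((t))$. By the theorem of Katz and Gabber \cite[1.4.1]{katz}, $r_0$ extends canonically to a lisse sheaf $r$ on $\mathbb G_m$ whose local representation $r_\infty$ at $\infty$ is tame. Its geometric monodromy group is the image of inertia at $0$, which is finite. The extension commutes with unramified twists, so Remark \ref{r:nzd} applies. Put $M=M(\mu_{p^\infty},r)$. This is a unit-root module with $\Fil M=pM$, and its localization at $0$ is $M^\cF_{R,v}$.

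\emph{Step 1: the operator $\psi$.} This step follows the argument for $(\varphi,\Gamma)$-modules in \cite{her}. It applies to $M$ and to its localizations. We have $M=\bigoplus_{i=0}^{p-1}t^iF(M)$. Put $\psi(\sum t^iFm_i)=m_0$. The identity $\partial(t^iFm)=t^iF((i+p\partial)m)$ shows that $\partial$ is bijective on $\ker\psi$. Divide $\Syn(M)$ by the acyclic subcomplex $[\ker\psi\oplus0\to\ker\psi]$, and identify $pM$ with $M$. The quotient has differentials
\[
x\mapsto((p\psi-1)x,\,p\partial x),\qquad(y,z)\mapsto p\partial y+(1-\psi)z.
\]
As $p\psi-1$ is bijective, we obtain
\begin{equation}\label{e:psi}
\Syn(M)\simeq[M\xrightarrow{1-\psi}M]\quad\text{in degrees }1,2.
\end{equation}

\emph{Step 2: the tame point.} Let inertia act on $r_\infty$ through a group of order $m$, prime to $p$. For $a\in\frac1m\Z$ let $M_{[a]}$ be the Galois invariants of $r_\infty\hat\otimes W(\bar\F_p)t^a$, where $t$ now denotes the parameter at $\infty$. These finite free $R$-modules give a completed grading of the localization $M_\infty$. The map $F$ sends $M_{[a]}$ isomorphically onto $M_{[pa]}$, and $\partial$ acts on $M_{[a]}$ as $a$. A homogeneous basis with degrees in $(0,1]$ is good, and for it $M_\infty^{\geq N}=\prod_{a>N}M_{[a]}$. This submodule is stable under $F$ and $\partial$, and $1-F$ is bijective on it. So $\bV(M_\infty)\to\Syn(M_\infty^{\geq N})$ is a quasi-isomorphism.

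Hence $\mathbb E_\infty=\Cone(\bV(M_\infty)\to\Syn(M_\infty))$ is the sum of the syntomic complexes of the parts $a<0$, $a=0$ and $0<a\leq N$ of $M_\infty/M_\infty^{\geq N}$. The first is acyclic by Step 1, since $\psi$ is locally nilpotent on it modulo $\fm$. On the third $F$ is nilpotent, so its class is a power of $p$. On the second $p-F$ is bijective. Therefore $\mathbb E_\infty$ is perfect and torsion, with
\[
\ch\mathbb E_\infty\doteq\det(1-\Phi_\infty\mid r_\infty^{I_\infty}).
\]
Over $\bar\Z_p\otimes R$, the representation $r_\infty$ is a sum of inductions, from unramified extensions, of representations $\chi\otimes u$. Here $\chi$ is a tame character of finite order and $u$ is unramified. So $\varepsilon(r_\infty,1)$ is a constant times a product of powers of Frobenius determinants on the $u$, and $\varepsilon(r_\infty,1)\doteq1$. Also $L(r_\infty,1)\doteq1$. It follows that $\ch\mathbb E_\infty\doteq e(r_\infty)$. As before, these symbols denote the elements defined by specialization at characters.

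\emph{Step 3: the global complex.} Let $M^*=M(\mu_{p^\infty},r^\vee)$. The duals of our local bases are good, because the matrices of $F$ are invertible over $\cE_R^\dagger$. Let $\Delta^*$ be the series attached to $M^*$. The difference of the constant terms at $0$ and $\infty$ identifies $M^*_c$ with $\Hom_R(M,R)=\mathrm R\!\Hom_R(M,R)$, and the transpose of $\psi$ is $F$. By \eqref{e:psi} and Proposition \ref{p:det}(2), $\Syn(M)/\fm$ has finite cohomology. So $\Syn(M)$ is perfect, and by duality
\[
\ch\Syn(M)=\Delta^*(1)\doteq\Delta^*(1)/\Delta^*(p).
\]

\emph{Step 4: the functional equation.} Enlarge $N_\infty$ so that \eqref{e:inj} holds. The triangle
\[
\mathbb C(M)\to\Syn(M)\to\mathbb E_v\oplus\mathbb E_\infty
\]
and Proposition \ref{p:det} show that $\mathbb E_v$ is perfect and torsion, and that
\[
\ch\mathbb E_v\cdot\ch\mathbb E_\infty\doteq\frac{L(\mathbb G_m,r^\vee,0)}{L(\mathbb G_m,r,1)}.
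\]
By the functional equation $L(r,s)=\varepsilon(r,s)L(r^\vee,1-s)$ of \cite{del}, applied with the differential $dt/t$, the right-hand side is $\doteq e(r_0)e(r_\infty)$. Hence $\ch\mathbb E_v\doteq e(r_0)$. Local $L$-factors are inductive, and $\varepsilon$-factors are inductive up to a constant independent of $\omega$. A change of additive character multiplies them by a constant and a unit of $R$. So $e(r_0)\doteq\mathsf e_{v,n}$.
\end{proof}

\section{The Iwasawa Main Conjecture}\label{s:imc}

\subsection{The $\mu$-invariant over $L_0$}
The module $X_{L_0}$ is finitely generated and torsion over $\Lambda_0$ \cite[Theorem 1.7]{ot}. Let $\mathsf Z\in Q(\Lambda_0)$ be the rational function of Frobenius with $\omega(\mathsf Z)=q^{\mathsf d(A)}L(A,\omega,1)$ for $\omega\in\hat\Gamma_0$. The first equality below was known for Jacobians, for semistable $A$, and when the Tate--Shafarevich groups are finite; see \cite{llstt}, where the last case is derived from work of Ulmer.

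\begin{proposition}\label{p:mu}
We have $\mu(X_{L_0})=\mu(\mathsf Z)=\mu(\mathsf L_0)$.
\end{proposition}

\begin{proof}
Let $K_n$ be the $n$th layer of $L_0$, with group $G_n$. Let $\pi_n\in\Lambda_0$ be the $p^n$th cyclotomic polynomial in the Frobenius, and let $d_n$ be its degree. Let $J_n\subset\Z[G_n]$ be the kernel of $\pi_n$. Consider the twist $A_n=J_n\otimes A\subset\mathrm{Res}_{K_n/K}A$. Its $L$-function is $\prod L(A,\omega,s)$, the product being over the $\omega\in\hat\Gamma_0$ of order $p^n$. So $L(A_n,1)\neq0$ for $n\gg0$. By \cite{kt}, the group $A_n(K)$ and the Tate--Shafarevich group $\mathrm{Sha}(A_n)$ are then finite, and
\begin{equation}\label{e:bsd}
q^{\mathsf d(A_n)}L(A_n,1)=\frac{|\mathrm{Sha}(A_n)|\prod_vc_v(A_n)}{|A_n(K)|\,|A_n^t(K)|},
\end{equation}
where the $c_v$ are the Tamagawa numbers.

N\'eron models commute with \'etale base change. So $\mathsf d(A_n)=d_n\mathsf d(A)$. Moreover, if $\Pi_v$ is the geometric component group of $A$ at $v$, that of $A_n$ is $J_n\otimes\Pi_v\subset\Z[G_n]\otimes\Pi_v$. Hence $c_v(A_n)\leq|\Pi_v|^{\deg v}$. The group $A_n(K)[p^\infty]$ is the kernel of $\pi_n$ on the cofinitely generated $\Z_p$-module $A(L_0)[p^\infty]$, so its order is bounded in $n$. The same holds for $A_n^t\simeq J_n\otimes A^t$.

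Consider the restriction map
\[
\Sel_{p^\infty}(A_n/K)\to\Sel_{p^\infty}(A_n/L_0)^{\Gamma_0}\simeq(X_{L_0}/\pi_n)^\vee.
\]
Its kernel lies in $\coh^1(\Gamma_0,A_n(L_0)[p^\infty])$, whose order is at most $|A_n(K)[p^\infty]|$. Its cokernel has order at most $\prod_vc_v(A_n)$, by \cite[I.3.8]{mil}. Thus \eqref{e:bsd} gives
\[
v_p\bigl(|X_{L_0}/\pi_n|\bigr)=\sum_{\omega\text{ of order }p^n}v_p(\omega(\mathsf Z))+O(1).
\]
Dividing by $d_n$ and letting $n\to\infty$ proves the first equality.

Now let $\omega\in\hat\Gamma_0$ and $v\in S$. The ratio $\varepsilon(\rho_v,1)/\varepsilon(\rho_v\otimes\omega^{-1},1)$ is a fixed power of $\omega([v])$. The factor $L(\rho_v^\vee\otimes\omega,0)$ contributes nothing to $\mu$. So $v$ contributes
\[
\mu(P_v)-\mu\bigl(\det(1-q_v^{-1}[v]\,\Phi_v\mid\rho_v^{I_v})\bigr)
\]
to $\mu(\mathsf L_0/\mathsf Z)$, where $P_v$ is defined as for $v\notin S$. Let $\mathcal S$ be the largest semi-abelian subvariety fixed by inertia in the semistable reduction of $A^t$. It is ordinary. The rank of $\rho_v^{I_v}$ is $\dim\mathcal S$. Among the Frobenius eigenvalues occurring in $P_v$, exactly $\dim\mathcal S$ are units, and the others are units times $q_v$. So both terms equal $-v_p(q_v)\dim\mathcal S$.
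\end{proof}

\subsection{The Selmer complex over $\tilde\Lambda$}
Let $R$ be a coefficient ring which is a quotient of $\tilde\Lambda$. Let $\bS_R$ be the Selmer complex of $M_R$ for the local conditions
\[
\bV(M^\cF_{R,v})\quad(v\in Z\setminus S),\qquad\Syn(M^\cF_{R,v})\quad(v\in S).
\]
Its terms are flat and complete, and $\bS_R=\bS_{\tilde\Lambda}\otimes_{\tilde\Lambda}R$.

\begin{proposition}\label{p:level}
The complex $\bS_{\tilde\Lambda}$ is perfect and torsion. For every $n$, the complex $\bS_{\Lambda_n}$ is torsion and
\[
\ch\bS_{\Lambda_n}\doteq\mathsf L_n\cdot\prod_{v\in Z\setminus S}P_v.
\]
\end{proposition}

\begin{proof}
Fix $n$. At the places of $S$ choose bases as in Lemma \ref{l:basis}, and take the $N_v$ big enough for \eqref{e:inj} to hold. By that lemma there is a triangle
\[
\mathbb C(M_{\Lambda_n})\to\bS_{\Lambda_n}\to\bigoplus_{v\in S}\mathbb E_v.
\]
The crystalline and $\ell$-adic characteristic polynomials of an abelian variety over a finite field agree. So $L(M_{\Lambda_n},p^{-s})$ specializes at $\omega$ to $L_Z(A,\omega,s)$. The claims about $\bS_{\Lambda_n}$ now follow from Propositions \ref{p:det} and \ref{p:eps}. Those about $\bS_{\tilde\Lambda}$ follow from the case $n=0$ and \S\ref{ss:ch}.
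\end{proof}

\subsection{The comparison with the Selmer group}\label{su:cmp}

\begin{proposition}\label{p:cmp}
The hypothesis of Lemma \ref{l:unr} holds for all $v\in Z\setminus S$; put $h=\prod_{v\in Z\setminus S}h_v$. Let $L'$ be one of $L$, $\tilde L$, $L_0$, with Iwasawa algebra $\Lambda'$.
\begin{enumerate}
\item $X_{L'}$ is finitely generated over $\Lambda'$. The modules $\coh^1(\bS_{\Lambda'})$ and $\coh^2(\bS_{\Lambda'})$ have the same rank as $X_{L'}$, and the other cohomology modules are torsion.
\item If $L'$ is $L$ or $\tilde L$ and $X_{L'}$ is torsion, then
\[
(\nabla_{A/L'}\cdot\ch\bS_{\Lambda'})=h\cdot\dag_{A/L'}\cdot\CH_{\Lambda'}(X_{L'}).
\]
\item In $\Lambda_0$ we have $\mu(\ch\bS_{\Lambda_0})=\mu(h)+\mu(X_{L_0})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E/K$ be a finite layer of $L'$, and write $\bS_E$ for $\bS_{\Z_p[\Gal(E/K)]}$. The local complexes have no $\coh^0$. So a subgroup $W$ of a local $\coh^1$ defines a subcomplex whose only cohomology is $W$: take the whole term of degree $0$, and the $1$-cocycles with class in $W$. Let $\mathbb K_E$ be the Selmer complex defined in this way by the groups $A^t(E_w)^\wedge$, for $w$ above $Z$. Let $\bS'_E$ be obtained from $\bS_E$ by shrinking the conditions above $S$ to those defined by the $\cF(E_w)$. By Lemma \ref{l:exp} there are maps
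\begin{equation}\label{e:zig}
\bS_E\longleftarrow\bS_E'\longrightarrow\mathbb K_E,
\end{equation}
compatible with corestriction. The cone of the left map has cohomology $\bigoplus_{w\mid S}Y_2(E_w)$ in degree $1$ and $\bigoplus_{w\mid S}Y_3(E_w)$ in degree $2$. The cone of the right map has cohomology only in degree $1$, namely
\[
\bigoplus_{w\mid S}Y_1(E_w)\ \oplus\bigoplus_{w\mid v\in Z\setminus S}A^t(E_w)^\wedge/V_{\Z_p[\Gal(E_w/K_v)]}.
\]

Global and local flat duality (\cite[III.6--8]{mil}, \cite{dh}) give the Cassels--Poitou--Tate sequence
\begin{multline*}
0\to\Sel_{p^m}(A^t/E)\to\coh^1_{\rm fl}(U_E,A^t[p^m])\to\bigoplus_{w\mid Z}\coh^1(E_w,A^t)[p^m]\to\Sel_{p^m}(A/E)^\vee\\
\to\coh^2_{\rm fl}(U_E,A^t[p^m])\to\bigoplus_{w\mid Z}\coh^2_{\rm fl}(E_w,A^t[p^m])\to A(E)[p^m]^\vee\to0.
\end{multline*}
Compare it, by Lemma \ref{l:comp}, with the long exact sequence of the cone defining $\mathbb K_E/p^m$. We find that $\mathbb K_E/p^m$ has finite cohomology. So $\mathbb K_E$ has finitely generated cohomology, in degrees $1,2,3$, and
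\[
\coh^1(\mathbb K_E)=\varprojlim_m\Sel_{p^m}(A^t/E),\qquad\coh^3(\mathbb K_E)=A(E)[p^\infty]^\vee.
\]
Moreover $\coh^2(\mathbb K_E)$ and $X_E$ are extensions of the same two modules, functorially in $E$. Since $\bS_E$ is perfect, Lemma \ref{l:Y} shows that all the complexes in \eqref{e:zig} have finitely generated cohomology. For $E=K$ this gives the hypothesis of Lemma \ref{l:unr}.

Now take the limit over $E$ of the long exact sequences. This is exact by compactness, and $\varprojlim\coh^i(\bS_E)=\coh^i(\bS_{\Lambda'})$. The limits of the cones are induced from the decomposition groups $\Gamma'_v$. They are finitely generated and torsion, with the following characteristic ideals.
\begin{itemize}
\item For $v\in Z\setminus S$, Lemma \ref{l:unr} gives $(h_v)$ if $\Gamma'_v\neq0$, and $(m_vh_v)$ if $\Gamma'_v=0$.
\item For $v\in S$ we have $\Gamma'_v\neq0$, and by Lemma \ref{l:Y} the three limits are induced from finitely generated $\Z_p$-modules. So their characteristic ideals $y_{1,v},y_{2,v},y_{3,v}$ have $\mu=0$, and they are trivial if $\Gamma'_v$ has rank at least $2$. If $L'/K$ is ramified at $v$ and $\Gamma'_v\simeq\Z_p$, all three equal $(\dag_v)$.
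\end{itemize}
The alternating sum of the ranks of the $\coh^i(\bS_{\Lambda'})$ is zero, because $\bS_{\tilde\Lambda}$ is torsion. This proves (1).

Suppose that $X_{L'}$ is torsion. By (1), $\bS_{\Lambda'}$ and $\mathfrak S=\varprojlim\coh^1(\mathbb K_E)$ are torsion, and
\begin{equation}\label{e:euler}
(\ch\bS_{\Lambda'})=\frac{\CH(X_{L'})}{\CH(\mathfrak S)\,\CH(A(L')[p^\infty]^\vee)}\cdot h\cdot\prod_{\Gamma'_v=0}m_v\cdot\prod_{v\in S}\frac{y_{1,v}\,y_{3,v}}{y_{2,v}}.
\end{equation}
We determine $\mathfrak S$ by a standard argument of Perrin-Riou. The quotient of $\mathfrak S$ by $\varprojlim A^t(E)[p^\infty]$ is $\varprojlim T_p\Sel_{p^\infty}(A^t/E)$. Restriction of Selmer groups from $E$ to $L'$ has finite kernel, because $A^t(E)[p^\infty]$ is finite and $L'/E$ is abelian. So this quotient embeds, up to the involution $\gamma\mapsto\gamma^{-1}$, in $\Hom_{\Lambda'}(\Sel_{p^\infty}(A^t/L')^\vee,\Lambda')$. That module is torsion-free, so the quotient vanishes. Hence $\mathfrak S=\varprojlim A^t(E)[p^\infty]$. This is finitely generated over $\Z_p$, and it is isomorphic to $T_p(A^t(L'))$ when $L'/K$ is a $\Z_p$-extension. So the first denominator in \eqref{e:euler} is $(\nabla_{A/L'})$, which has $\mu=0$. Assertions (2) and (3) follow.
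\end{proof}

\subsection{The proof of Theorem \ref{t:main}}
Uniqueness holds because $\dag_{A/L}\neq0$ and an element of $\Lambda_\Gamma$ is determined by its values on $\hat\Gamma$.

Let $\xi\in Q(\tilde\Lambda)^\times$ represent $h^{-1}\ch\bS_{\tilde\Lambda}$. By Proposition \ref{p:level}, Lemma \ref{l:unr} and \S\ref{ss:ch}, it has an image $\xi_n\in Q(\Lambda_n)^\times$ for every $n$, and
\[
\mathsf L_n/\xi_n=c_nu_n\qquad\text{with }c_n\in\bar\Q_p^\times,\ u_n\in(\bar\Z_p\otimes\Lambda_n)^\times.
\]
Project this identity to $\Lambda_0$ and take $\mu$-invariants. Propositions \ref{p:mu} and \ref{p:cmp}(3) give
\[
v_p(c_n)=\mu(\mathsf L_0)-\mu(\xi_0)=0.
\]
So we may take $c_n=1$.

An automorphism $\tau\in\Gal(\bar\Q_p/\Q_p)$ raises the additive characters to a power $a\in\F_p^\times$. This change multiplies the ratio of $\varepsilon$-factors in \eqref{e:L} by a value of $\omega$ at $a\in K_v^\times$, which is $1$ since $\omega$ has $p$-power order. Hence $\tau(\mathsf L(\omega))=\mathsf L(\tau\omega)$, and therefore $u_n\in\Lambda_n^\times$. The $u_n$ are compatible, so they define a unit of $\tilde\Lambda$. Multiplying $\xi$ by this unit, we arrange that
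\[
\xi_n=\mathsf L_n\quad\text{for all }n.
\]

Since $\dag_{A/\tilde L}=1$, Proposition \ref{p:cmp} shows that $X_{\tilde L}$ is torsion and that $\nabla_{A/\tilde L}\,\xi$ generates its characteristic ideal. This element lies in $\tilde\Lambda$ and satisfies \eqref{e:intp}. The theorem follows if $L=\tilde L$.

Suppose that $L\neq\tilde L$. Then $\tilde\Gamma$ has rank at least $2$, so $\xi\in\tilde\Lambda$. Its image $\bar\xi\in\Lambda_\Gamma$ satisfies $\omega(\bar\xi)=\mathsf L(\omega)$ for all $\omega\in\hat\Gamma$. The image of $h$ in $\Lambda_\Gamma$ is non-zero, by Lemma \ref{l:unr}. If $X_L$ is torsion, then $h\bar\xi$ represents $\ch\bS_{\Lambda_\Gamma}$. By Proposition \ref{p:cmp}(2), the element
\[
\mathcal L_{A/L}:=\nabla_{A/L}\,\dag_{A/L}^{-1}\,\bar\xi
\]
generates $\CH_{\Lambda_\Gamma}(X_L)$, and it satisfies \eqref{e:intp}.

If $X_L$ has rank $k>0$, let $\mathfrak p=\ker(\tilde\Lambda\to\Lambda_\Gamma)$. By Proposition \ref{p:cmp}(1), a minimal free complex representing $\bS_{\tilde\Lambda}\otimes\tilde\Lambda_{\mathfrak p}$ is a $k\times k$ matrix in degrees $1,2$, with entries in $\mathfrak p\tilde\Lambda_{\mathfrak p}$. So $h\xi\in\mathfrak p$, and $\bar\xi=0$. The theorem then holds with $\mathcal L_{A/L}=0$.\qed

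\subsection{The proof of Theorem \ref{t:ell}}\label{su:ell}
Let $A$ be as in Theorem \ref{t:ell}. For $v\in S$ the character $\rho_v$ is unramified. Its value $\alpha_v$ at $\Phi_v$ is the unit root at a good place. It is $1$ at a split and $-1$ at a non-split multiplicative place. So our $\dag_{A/L}$ agrees up to a unit with that of \cite{tan26,ttt}. The same holds for $\nabla_{A/L}$, by \cite[\S2.2.1]{tan26}. Also, $\mathsf d(A)$ is $\kappa-1$ plus one twelfth of the degree of the discriminant. Tan's element is characterized by \cite[\S1.3.1]{tan26}
\begin{equation}\label{e:tan}
\omega(\dag_{A/L})\,\omega(\mathscr L_{A/L})=\omega(\nabla_{A/L})\cdot\alpha_{D_\omega}^{-1}\,\Xi_{S,\omega}\,\tau_\omega\,q^{\mathsf d(A)}L(A,\omega,1)
\end{equation}
for all $\omega$ with $\omega(\dag_{A/L})\neq0$. Here $D_\omega$ is the conductor and $\tau_\omega=\prod_v\tau_{\omega,v}$ is the Gauss sum. In our conventions
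\[
\tau_{\omega,v}=\frac{\varepsilon(\omega|_{G_{K_v}},0)}{\varepsilon(1,0)}=\frac{\varepsilon(1,1)}{\varepsilon(\omega^{-1}|_{G_{K_v}},1)}.
\]
Up to the sign $\prod\alpha_v$, taken over the multiplicative $v\in S$, the factor $\alpha_{D_\omega}^{-1}\Xi_{S,\omega}$ equals $\prod_{v\in S}\alpha_v^{-\ord_vD_\omega}\,\Xi_v$. Here $\Xi_v=1$ if $\omega$ is ramified at $v$. Otherwise, with $x=\omega([v])$,
\[
\Xi_v=\begin{cases}(1-\alpha_v^{-1}x)(1-\alpha_v^{-1}x^{-1})&\text{if $v$ is good},\\ 1-\alpha_v^{-1}x^{-1}&\text{if $v$ is multiplicative}.\end{cases}
\]

We compare this with \eqref{e:L}. The ratio of $\varepsilon$-factors at $v\in S$ is $\alpha_v^{-\ord_vD_\omega}\tau_{\omega,v}$. If $\omega$ is ramified at $v$, all the local $L$-factors at $v$ are $1$. Otherwise the ratio of $L$-factors in $e(\rho_v\otimes\omega^{-1})$ is
\[
(1-\alpha_v^{-1}x^{-1})/(1-\alpha_vx/q_v),
\]
and multiplying it by the Euler polynomial of $A$ at $v$ gives $\Xi_v$. Finally, $\prod_{v\notin S}\tau_{\omega,v}=\omega(\gamma)$ for a fixed $\gamma\in\Gamma$. So \eqref{e:tan} and \eqref{e:intp} show that $\mathscr L_{A/L}$ is $\mathcal L_{A/L}$ times a unit of $\Lambda_\Gamma$. Theorem \ref{t:ell} now follows from Theorem \ref{t:main}.\qed

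\section{The non-ordinary case}\label{s:non}

One direction of Theorem \ref{t:fg} is Proposition \ref{p:cmp}(1). The other rests on the vanishing of universal norms. The lemma below is a characteristic $p$ analogue of the results of \cite{sch}.

\subsection{Universal norms}

\begin{lemma}\label{l:norm}
Let $E_\infty/E_0$ be a totally ramified $\Z_p$-extension of a local field of characteristic $p$, with layers $E_j$. Let $\mathcal H$ be a $p$-divisible formal group over $\cO_{E_0}$ whose special fibre has no multiplicative part. Then every element of $\mathcal H(\cO_{E_0})$ which is a norm from each $E_j$ is zero.
\end{lemma}

\begin{proof}
Let $\nu$ be the valuation with $\nu(E_0^\times)=\Z$, and apply it to points by taking the minimum over coordinates. By the hypothesis there is an $m\geq1$ such that, on the special fibre, $[p^m]$ factors through the $(m+1)$st power of Frobenius. Hence
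\[
\nu([p^m]x)\geq\min\bigl(p^{m+1}\nu(x),\,\nu(x)+1\bigr).
\]
By the Hasse--Arf theorem, the first lower ramification break of $E_{j+m}/E_j$ is at least $p^j$. So $\nu(\tau x-x)\geq\nu(x)+p^{-m}$ for $x\in\mathcal H(\cO_{E_{j+m}})$ and $\tau\in\Gal(E_{j+m}/E_j)$. In the formal group, the norm of $x$ is $[p^m]x+\sum_\tau(\tau x-x)$. Therefore
\[
\nu(\mathrm N_{E_{j+m}/E_j}x)\geq\min\bigl(p^{m+1}\nu(x),\,\nu(x)+p^{-m}\bigr).
\]
Start with $x\in\mathcal H(\cO_{E_{mk}})$, so that $\nu(x)\geq p^{-mk}$, and apply this inequality $k$ times. After $\lceil mk/(m+1)\rceil$ steps the bound is at least $p^{-m}$, and each further step adds $p^{-m}$. So the norm to $E_0$ has valuation at least $p^{-m}\lfloor k/(m+1)\rfloor$, which tends to infinity with $k$.
\end{proof}

\subsection{The proof of Theorem \ref{t:fg}}
Suppose that $X_L$ is finitely generated and that $A$ is not potentially ordinary at some $v\in S$. We keep the notation from the beginning of \S\ref{s:loc}. Let $\mathcal H$ be the quotient of $\cF'$ by its multiplicative part. It has positive dimension. Let $I$ be the image of $\cF(K_v)$ in $\mathcal H(\cO')$.

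By Tan's criterion \cite[\S1.2]{tan14}, finite generation of $X_L$ implies that $\coh^1(\Gamma_v,A(LK_v))$ is cofinitely generated over $\Z_p$. Choose a ramified $\Z_p$-extension $E_\infty/K_v$ inside $LK_v$, and let $E$ run through its layers. By local duality, the cokernel of $\varprojlim A^t(E)^\wedge\to A^t(K_v)^\wedge$ is finitely generated over $\Z_p$. By the bound on $Y_1$ in Lemma \ref{l:Y}, so is the cokernel of $\varprojlim\cF(E)\to\cF(K_v)$.

For a high enough layer $E$, the extension $E_\infty K'/EK'$ is totally ramified with group $\Gal(E_\infty/E)$. By Lemma \ref{l:norm}, the $E$-component of any element of $\varprojlim\cF(E)$ maps to zero in $\mathcal H$. So does its norm to $K_v$, since the kernel of the map to $\mathcal H$ is Galois stable. Hence $I$ is finitely generated over $\Z_p$, say by $k$ elements.

Let $\nu$ be the valuation of $K'$, and let $I_j$ be the quotient of $I$ by the points with $\nu\geq p^j$. In characteristic $p$ we have $\nu([p]x)\geq p\,\nu(x)$. So $I_j$ is killed by $p^j$, and $|I_j|\leq p^{jk}$. On the other hand, $\cF(K_v)\to\mathcal H(\cO')$ is an analytic map with non-zero differential, because $\Lie A^t_{K_v}$ spans $\Lie\cF'\otimes K'$. So the valuations of the elements of $I$ include an infinite arithmetic progression. This gives $\log|I_j|\geq\eta p^j$ for some $\eta>0$ and all large $j$, a contradiction.\qed

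\end{document}
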